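\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{cor}[theorem]{Corollary}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\newcommand{\la}{\lambda}
\newcommand{\ula}{\underline{\lambda}}
\newcommand{\om}{\omega}
\newcommand{\mU}{\mathcal U}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\mR}{\mathcal R}
\newcommand{\mC}{\mathcal C}
\newcommand{\mS}{\mathcal S}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bfm}{\mathbf{m}}
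\newcommand{\an}[1]{\langle #1\rangle}

\title[Fusion products and PBW degenerations]{Fusion products and PBW degenerations: universality and counterexamples in rank two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Feigin and Loktev conjectured that a fusion product of irreducible representations of a simple Lie algebra, and in particular its graded character, does not depend on the evaluation points. We determine what dependence actually occurs. For the algebras $\fsl_N$ with $N$ unbounded, the coefficients of the graded characters, viewed as functions of the points, span the group of \emph{all} affine invariant constructible functions defined over $\bQ$. We also show that $\fsl_2$ is the only simple Lie algebra for which the conjectured independence holds: it fails for the graded characters already in types $\mathrm A_2$, $\mathrm B_2$ and $\mathrm G_2$. Both results are obtained by locating weighted PBW degenerations inside fusion products.
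\end{abstract}

\maketitle

\section*{Introduction}

A degeneration of a representation is usually defined with the help of an auxiliary choice, and one of the first questions is whether this choice matters. For PBW degenerate Schubert varieties the choice is a highest weight, and Makhlin~\cite{M} showed that, contrary to expectations, it does matter. We study the same question for the fusion product, a closely related construction in which the choice is a configuration of points on the line.

Let $\fg$ be a complex simple Lie algebra, let $L_{\la_1},\ldots,L_{\la_n}$ be finite-dimensional irreducible representations and let $z_1,\ldots,z_n$ be distinct complex numbers. The current algebra $\fg[t]$ acts on $L_{\la_1}\otimes\ldots\otimes L_{\la_n}$ by evaluation at these points. The product of the highest weight vectors is cyclic, so the degree in $t$ induces a filtration. The associated graded module is the fusion product of Feigin and Loktev~\cite{FL}. The graded multiplicities of its irreducible components are $q$-analogs of tensor product multiplicities, known as generalized Kostka polynomials.

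Conjecture 1.8 in~\cite{FL} states that the fusion product is independent of the points and is associative. The independence was proved there for $\fsl_2$. In higher rank it is known for fundamental representations in type $\mathrm A$ (\cite{CL}), for Kirillov--Reshetikhin modules (\cite{AK,DK,N}), for various Demazure modules (\cite{FoL,CV}) and for some further families (see~\cite{KL,DF,KM1}). The recent paper~\cite{KM2} lists the general case as open.

There are two evident constraints on a graded multiplicity as a function of the points. It is invariant under the substitutions $z_j\mapsto az_j+b$, and its level sets are constructible and defined over $\bQ$. Our first result, Theorem~\ref{universal}, says that there are no others: \emph{every integer-valued constructible function with these two properties is an integer linear combination of graded multiplicities in fusion products of irreducible $\fsl_N$-modules}. Here $N$ is large, and the products may have further factors placed at arbitrary further points. For example, for each algebraic number $\tau\ne0,1$ there is a fusion product whose graded character differs from the generic one whenever $z_3-z_1=\tau(z_2-z_1)$. More generally, the graded characters determine the sequence of points up to affine transformations and conjugation over $\bQ$.

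This does not say what happens for a given Lie algebra. Our second result, Theorem~\ref{ranktwo}, is that \emph{the graded characters of fusion products of irreducible $\fg$-modules are independent of the points if and only if $\fg=\fsl_2$}. In particular, both parts of the conjecture fail for $\fsl_3$, $\mathfrak{sp}_4$ and $\mathrm G_2$.

The two proofs share a reduction carried out in Section~\ref{general}. A factor with a large highest weight is known to relate a two-fold fusion product to the PBW filtration (see~\cite{Fo}). We show that many such factors produce the weighted PBW filtrations of~\cite{FFR,FFFM}, for which the degenerate representations have monomial annihilators. It follows that graded characters determine the Hilbert functions of certain arrangements of affine subspaces. The description of dual spaces by polynomials with vanishing conditions, and the study of these polynomials by restriction to diagonals, go back to~\cite{FS}. In Section~\ref{univ} we show that the arrangements are rich enough to encode any equation. In Section~\ref{counterex} we find an arrangement with a non-constant Hilbert function which involves only the three positive roots of $\fsl_3$. None of the proofs uses a computer.

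\section{Preliminaries}

We fix the notation for fusion products and then collect the facts about PBW degenerations that will be needed.

\subsection{Fusion products}

Let $\alpha_i$ and $\om_i$ be the simple roots and the fundamental weights of $\fg$. The subalgebra $\fn_-$ is spanned by root vectors $f_\alpha$ of weight $-\alpha$, where $\alpha$ is a positive root. We write $\supp\alpha$ for the set of those $i$ for which $\alpha_i$ occurs in $\alpha$. The irreducible representation $L_\la$ has highest weight vector $v_\la$. In a module with highest weight $\la$ the vectors of weight $\la-\gamma$ are said to have \emph{depth} $\gamma$, and the corresponding weight space is marked with the superscript $\gamma$. The depth of a monomial in the $f_\alpha$ is the sum of its roots. We write $\beta\le\gamma$ if $\gamma-\beta$ is a nonnegative combination of simple roots.

In order to treat all numbers of factors at once, let $\mZ$ be the set of infinite sequences $z=(z_1,z_2,\ldots)$ of pairwise distinct complex numbers. For a tuple of dominant integral weights $\ula=(\la_1,\ldots,\la_n)$ let $M=M(\ula,z)$ be the space $\bigotimes L_{\la_j}$, on which $x\otimes g(t)\in\fg[t]$ acts as $\sum_j g(z_j)x^{(j)}$. Here $x^{(j)}$ is $x$ acting in the $j$th factor. Put $v=\bigotimes v_{\la_j}$ and
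\[M_{\le l}=\mU(\fg[t])_{\le l}\,v=\mU(\fn_-[t])_{\le l}\,v,\]
where the subscript bounds the total degree in $t$. The fusion product is $\bigoplus_l M_{\le l}/M_{\le l-1}$.

\begin{definition}
A function $\mZ\to\bZ$ is \emph{visible} for $\fg$ if it is an integer linear combination of finitely many functions $z\mapsto\dim M(\ula,z)_{\le l}^\gamma$, with arbitrary $n$, $\ula$, $l$ and $\gamma$.
\end{definition}

The coefficients of the graded characters span the same group, and so do those of the generalized Kostka polynomials. Constants are visible, as one sees by taking $\gamma=0$. The conjecture of Feigin and Loktev predicts that nothing else is.

\begin{definition}
A function $\mZ\to\bZ$ is \emph{constructible} if it is an integer linear combination of finitely many indicator functions $[P(z)=0]$, where each $P$ is a homogeneous polynomial in the differences $z_i-z_j$ with integer coefficients.
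\end{definition}

These functions form a ring, since $[P=0][Q=0]=[P=0]+[Q=0]-[PQ=0]$. Thus they are the affine invariant functions of finitely many coordinates that are constructible over $\bQ$ in the usual sense.

\begin{proposition}\label{easy}
Every visible function is constructible.
\end{proposition}
\begin{proof}
Apply to $v$ all monomials in the $f_\alpha\otimes t^k$ of depth $\gamma$ and degree at most $l$. In a rational basis we obtain a matrix of rank $\dim M^\gamma_{\le l}$, each column of which consists of homogeneous polynomials in $z$ of one degree. Its minors are therefore homogeneous. Translations of $t$ preserve $\mU(\fg[t])_{\le l}$, so the rank is unchanged if every $z_j$ is replaced with $z_j-z_1$.
\end{proof}

\begin{remark}\label{levi}
If $\gamma$ is supported on a subdiagram of the Dynkin diagram, then the spaces $M^\gamma_{\le l}$ depend only on this subdiagram and on the corresponding coordinates of the $\la_j$. Hence a function visible for a connected subdiagram is visible for $\fg$.
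\end{remark}

\subsection{Weighted PBW degenerations}

Until the end of Section~\ref{general} we assume that the Dynkin diagram of $\fg$ is a path with consecutive nodes $1,\ldots,r$. Multiple edges are allowed. Let $\mR$ be the set of intervals $[i,j]$ with $1\le i\le j\le r$. We identify $[i,j]$ with the root $\alpha_i+\ldots+\alpha_j$. Two intervals are \emph{nested} if they have the form $[i,j]$ and $[i',j']$ with $i<i'\le j'<j$.

\begin{definition}
Let $\Pi_{\om_k}\subset\bZ_{\ge0}^\mR$ consist of the indicator vectors of all sets of pairwise nested intervals containing $k$, including the empty set. For $\la=\sum a_k\om_k$ let $\Pi_\la$ be the Minkowski sum in which $\Pi_{\om_k}$ is taken $a_k$ times.
\end{definition}

Note that $\Pi_\la$ is closed under decreasing coordinates. For an exponent vector $T$ write $f^T=\prod f_\alpha^{T_\alpha}$, with the factors in any fixed order.

\begin{theorem}[{\cite[Theorem 1.5 and Proposition 3.7]{FFL}}]\label{fflv}
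If $\fg$ is of type $\mathrm A_r$, then the vectors $f^Tv_\la$ with $T\in\Pi_\la$ form a basis of $L_\la$.
\end{theorem}

Let $\mC$ be a finite list of subsets of $\{1,\ldots,r\}$, possibly with repetitions, which includes the full set. Assign to $f_\alpha$ the degree
\[d_\alpha=\#\{C\in\mC\mid C\cap\supp\alpha\ne\varnothing\}.\]
Filter $L_\la$ by the degree of the monomials applied to $v_\la$, and denote the associated graded space by $L_\la^d$. We have $d_{\alpha+\beta}<d_\alpha+d_\beta$, so $L^d_\la$ is a module over the polynomial ring in the $f_\alpha$. It is generated by the image $v_\la^d$ of $v_\la$.

In type $\mathrm A$ the next statement is essentially contained in~\cite{FFR,FFFM}. We include the standard proof via Cartan components (compare~\cite[Section 2]{M}) because we need degrees of the above special form.

\begin{proposition}\label{monomial}
For every $\bfm\in\bZ_{\ge0}^\mR$ the list $\mC$ can be chosen so that the following holds for all $T$ with $0\le T\le\bfm$ coordinatewise.
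\begin{enumerate}[label=(\alph*)]
\item No other commutative monomial in the root vectors has the same depth and degree as $f^T$.
\item For every $\la$ one has $f^Tv_\la^d\ne0$ if and only if $T\in\Pi_\la$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\gamma$ be the depth of $f^\bfm$. We only consider the finitely many monomials of depth at most $\gamma$.

First let $\fg$ be of type $\mathrm A_r$. Compose $\mC$ of the full set and the complements of all proper intervals $I$, with positive multiplicities. Their contributions to $d_\alpha$ are $1$ and $1-[\alpha\subset I]$. These functions form a basis in $\bQ^\mR$, so the multiplicities can be chosen to make the degrees of all our monomials distinct. This gives (a).

If two intervals $\alpha,\beta$ intersect and neither contains the other, then $d_\alpha+d_\beta>d_{\alpha\cup\beta}+d_{\alpha\cap\beta}$. Indeed, each $C$ contributes at least as much to the left as to the right, and the complement of $\alpha\cap\beta$ contributes more. Hence, in a monomial of least degree for its depth, any two intervals are either contained one in the other or are disjoint and not adjacent. A given depth $\sum b_i\alpha_i$ has only one such monomial: its intervals are the connected components of the sets $\{i\mid b_i\ge b\}$, $b\ge1$. Every $f^T$ with $T\in\Pi_{\om_k}$ is of this kind, so $f^Tv^d_{\om_k}\ne0$.

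The embedding of $L_\la$ as the Cartan component induces a homomorphism $L_\la^d\to\bigotimes_k(L^d_{\om_k})^{\otimes a_k}$. The image of $f^Tv_\la^d$ is a sum, with positive coefficients, over the ways of distributing $T$ among the tensor factors. By (a) different summands lie in different multigraded components. If $T\in\Pi_\la$, then one of them is nonzero, and so $f^Tv_\la^d\neq0$. The nonzero vectors $f^Tv^d_\la$ of a given depth have distinct degrees and are therefore linearly independent. By Theorem~\ref{fflv} those with $T\in\Pi_\la$ already account for the whole dimension. This gives (b).

For general $\fg$ add $N$ copies of every one-element set to the list just constructed. This increases $d_\alpha$ by $N|\supp\alpha|$. The number $|\supp\alpha|$ equals the height of $\alpha$ for $\alpha\in\mR$ and is smaller otherwise. So, for large $N$, a monomial involving a root outside $\mR$ has smaller degree than all monomials of the same depth involving no such root. This proves (a). It also shows that (b) can be checked in $L_\la/\fn'L_\la$, where $\fn'\subset\fn_-$ is the ideal spanned by the $f_\alpha$ with $\alpha\notin\mR$. The generators of $\fn_-/\fn'$ satisfy the Serre relations of type $\mathrm A_r$, and a comparison of dimensions identifies $\fn_-/\fn'$ with the algebra $\fn_-$ of type $\mathrm A_r$. In every type
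\begin{equation}\label{presentation}
L_\la=\mU(\fn_-)\Big/\sum_i\mU(\fn_-)f_{\alpha_i}^{a_i+1}.
\end{equation}
Hence $L_\la/\fn'L_\la$ is the irreducible module of type $\mathrm A_r$ with the same coordinates $a_i$, and (b) follows from the first case.
\end{proof}

\section{General observations}\label{general}

The aim of this section is to show that the Hilbert functions of certain subspace arrangements are visible. For a space of polynomials $A$ we denote by $A_{\le D}$ the subspace of elements of total degree at most $D$.

Let $V$ be a finite set of variables. A \emph{complex} on $V$ is a nonempty family $\Delta$ of subsets of $V$ closed under passing to subsets. Let $J_\Delta\subset\bC[V]$ be the ideal generated by the monomials $\prod_{s\notin S}s$ with $S\in\Delta$. For a monomial ideal $J$ and $\zeta\in\bC$ let $J(\zeta)$ be obtained from $J$ by replacing each variable $s$ with $s-\zeta$. Thus $J_\Delta(\zeta)$ consists of the polynomials which vanish whenever all variables from some set $S\notin\Delta$ equal $\zeta$.

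Given complexes $\Delta_1,\ldots,\Delta_n$ and $z\in\mZ$, put
\[I=\bigcap_{j=1}^nJ_{\Delta_j}(z_j),\qquad p(t)=\prod_{j=1}^n(t-z_j).\]
Let $I^\circ\subset I$ consist of the elements of degree less than $n$ in each variable.

\begin{definition}
A map $c:V\to\{1,\ldots,n\}$ is \emph{admissible} if $c^{-1}(j)\in\Delta_j$ for all $j$. Let $X$ be the set of admissible maps, and let $z_c\in\bC^V$ be the point with coordinates $z_{c(s)}$.
\end{definition}

\begin{lemma}\label{lagrange}
Let $l\ge0$ and $D=(n-1)|V|-l-1$. Then $I^\circ_{\le D}$ is isomorphic to the space of functions $\mu:X\to\bC$ such that $\sum_c\mu(c)g(z_c)=0$ for all $g\in\bC[V]_{\le l}$. The isomorphism commutes with the permutations of $V$ preserving all $\Delta_j$.
\end{lemma}
\begin{proof}
By Lagrange interpolation, a polynomial of degree less than $n$ in each variable can be uniquely written as
\[F=\sum_c\mu(c)\prod_{s\in V}\frac{p(s)}{s-z_{c(s)}},\]
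where $c$ runs over all maps and $\mu(c)$ is a nonzero multiple of $F(z_c)$. If $F\in I$, then $\mu$ vanishes outside $X$. Conversely, each summand with $c\in X$ lies in $I$. In the expansion of $F/\prod p(s)$ at infinity the coefficient of $\prod s^{-k_s-1}$ is $\sum_c\mu(c)\prod z_{c(s)}^{k_s}$. We have $\deg F\le D$ exactly when these coefficients vanish for $\sum k_s\le l$.
\end{proof}

Now fix a nonzero $\bfm\in\bZ^\mR_{\ge0}$ and let $V$ consist of $\bfm_\alpha$ variables of type $\alpha$ for each $\alpha\in\mR$. Let $\Lambda\subset\bC[V]$ be the ring of polynomials symmetric in the variables of each type. For $S\subset V$ let $T(S)\le\bfm$ record the number of variables of each type in $S$. Every dominant weight defines a complex
\[\Delta_\la=\{S\subset V\mid T(S)\in\Pi_\la\}.\]

\begin{theorem}\label{transfer}
Let $\Delta_j=\Delta_{\la_j}$ for arbitrary dominant weights $\la_1,\ldots,\la_n$. Then for every $D$ the function $z\mapsto\dim(I\cap\Lambda)_{\le D}$ is visible for $\fg$.
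\end{theorem}

To prove this we introduce a second filtration on $M=M(\ula,z)$. Choose $\mC$ as in Proposition~\ref{monomial}. Let $\gamma$ be the depth of $f^\bfm$, let $h$ be the height of $\gamma$ and put $K=hn$. For each member $C$ of $\mC$ append to $\ula$ the weight $\nu_C=h\sum_{i\in C}\om_i$, repeated $K$ times. The new factors are placed at $z_{n+1},z_{n+2},\ldots$. Let $M'$ be their tensor product and $v'$ its highest weight vector.

Let $\pi_\alpha(t)$ be the product of $t-z_j$ over the new factors whose set $C$ meets $\supp\alpha$, so that $\deg\pi_\alpha=Kd_\alpha$. The annihilator of $v'$ in $\fn_-[t]$ is the subalgebra
\[\fk=\bigoplus_\alpha f_\alpha\otimes\pi_\alpha\bC[t].\]
Let $\mU(\fk)_{\le l}$ be spanned by the products of elements of $\fk$ whose degrees in $t$ add up to at most $l$. Put $M_{(l)}=\mU(\fk)_{\le l}\,v\subset M$.

\begin{lemma}\label{screen}
The functions $z\mapsto\dim M_{(l)}^\beta$ are visible for all $l$ and all $\beta\le\gamma$.
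\end{lemma}
\begin{proof}
Let $B$ be the set of ordered monomials in the elements $f_\alpha\otimes t^k$ with $k<\deg\pi_\alpha$. These elements together with the $f_\alpha\otimes\pi_\alpha t^k$, $k\ge0$, form a basis of $\fn_-[t]$, and so do their leading terms. By the PBW theorem
\[\mU(\fn_-[t])_{\le l}=\sum_{b\in B}b\,\mU(\fk)_{\le l-\deg b},\qquad\text{so}\qquad (M\otimes M')_{\le l}=\sum_{b\in B}b\,(M_{(l-\deg b)}\otimes v').\]

The vectors $bv'$ span $M'$. By~\eqref{presentation}, in depths not exceeding $\gamma$ the module $L_{\nu_C}$ coincides with $\mU(\fn_-)/\sum_{i\notin C}\mU(\fn_-)f_{\alpha_i}$. The latter has a basis of ordered monomials in the $f_\alpha$ with $C\cap\supp\alpha\ne\varnothing$. Comparing characters, we see that the vectors $bv'$ of depth at most $\gamma$ are linearly independent.

For $x\in M$ the vector $b(x\otimes v')$ equals $x\otimes bv'$ plus terms whose second factor has smaller depth. Hence in depths $\beta\le\gamma$ the last displayed sum is direct and each $b$ acts injectively. Writing $\beta(b)$ for the depth of $b$, we obtain
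\[\dim(M\otimes M')^\beta_{\le l}=\sum_{b\in B}\dim M^{\beta-\beta(b)}_{(l-\deg b)}.\]
The left-hand side is visible. The term with $b=1$ is $\dim M^\beta_{(l)}$, and the other terms have smaller depth. The lemma follows by induction on $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{transfer}]
For $\la=|V|\sum\om_i$ the complex $\Delta_\la$ contains all subsets, so appending such weights to $\ula$ does not change $I$. We may thus assume that $n>D+1$, with $D\ge0$. Then $I_{\le D}=I^\circ_{\le D}$, and $l=(n-1)|V|-D-1$ satisfies $0\le l<K$.

Let $\overline X$ be the quotient of $X$ by the type-preserving permutations of $V$. It is the set of tuples $(T_1,\ldots,T_n)$ with $T_j\in\Pi_{\la_j}$ and $\sum T_j=\bfm$. Taking invariants in Lemma~\ref{lagrange} gives
\[\dim(I\cap\Lambda)_{\le D}=|\overline X|-R(z),\]
where $R(z)$ is the rank of the evaluation map $\Lambda_{\le l}\to\bC^{\overline X}$. We must show that $R$ is visible.

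Let $G_\bullet$ be the filtration on $M^\gamma$ induced by the weighted PBW filtrations of the factors, and let $e$ be the degree of $f^\bfm$. The spaces $G_i$ do not depend on $z$. We claim that
\[G_{e-1}\subset M^\gamma_{(Ke+l)}\subset G_e.\]
The middle space is spanned by the vectors
\begin{equation}\label{spanning}
\prod_i(f_{\beta_i}\otimes\pi_{\beta_i}t^{k_i})\,v,\qquad \sum\beta_i=\gamma,\quad K\sum d_{\beta_i}+\sum k_i\le Ke+l.
\end{equation}
Since $l<K$, we have $\sum d_{\beta_i}\le e$, which gives the second inclusion. Next, $\pi_\alpha(z_j)\ne0$ for $j\le n$, so $f_\alpha^{(j)}$ is the action on $M$ of some $f_\alpha\otimes\pi_\alpha g$ with $\deg g<n$. A monomial of depth $\gamma$ has at most $h$ factors. Hence $G_{e-1}\subset M_{(K(e-1)+hn)}=M_{(Ke)}$, which gives the first inclusion.

The quotient $G_e/G_{e-1}$ is a homogeneous component of $\bigotimes L^d_{\la_j}$. By Proposition~\ref{monomial} it has a basis of vectors $\bigotimes f^{T_j}v^d_{\la_j}$ indexed by $\overline X$. By part (a) of that proposition, a vector~\eqref{spanning} can have a nonzero image there only if $\prod f_{\beta_i}=f^\bfm$, and in that case the restriction on the $k_i$ is $\sum k_i\le l$. Label the factors by the variables $s\in V$ of the corresponding types. The coordinate of the image at $(T_1,\ldots,T_n)$ is
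\[\prod_{j,\alpha}\pi_\alpha(z_j)^{(T_j)_\alpha}\cdot\sum_c\prod_{s\in V}z_{c(s)}^{k_s},\]
with $c$ running over the corresponding orbit in $X$. Up to a nonzero factor independent of the $k_s$, this is the value on that orbit of the symmetrization of $\prod s^{k_s}$. Consequently
\[R(z)=\dim M^\gamma_{(Ke+l)}-\dim G_{e-1},\]
and Lemma~\ref{screen} completes the proof.
\end{proof}

\section{Universality}\label{univ}

In this section ``visible'' means visible for $\fsl_N$ for some $N$. By Remark~\ref{levi} the function is then visible for all larger $N$ as well.

\begin{theorem}\label{universal}
A function on $\mZ$ is visible if and only if it is constructible.
\end{theorem}

The complexes $\Delta_\la$ are rather special, since they come from intervals on a line. We will remove this restriction by showing that additional factors can be used to identify two variables.

\begin{definition}
A set $\mathcal J$ of nonzero monomial ideals in $\bC[V]$ is \emph{visible} if the function $z\mapsto\dim\big(\bigcap_jJ_j(z_j)\big)_{\le D}$ is visible for all $n$, all $J_1,\ldots,J_n\in\mathcal J$ and all $D$.
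\end{definition}

For any monomial ideals we have
\begin{equation}\label{product}
\bigcap_jJ_j(z_j)=\prod_jJ_j(z_j).
\end{equation}
Indeed, in the local ring of a point $a\in\bC^V$ the ideal $J_j(z_j)$ is generated by monomials in those $s-a_s$ for which $a_s=z_j$. These sets of variables are disjoint for different $j$.

\begin{lemma}\label{merge}
Let $\mathcal J$ be visible and contain the ideal $g\cdot(s,s')$, where $s\ne s'$ are variables and $g$ is a monomial. Then the images of the ideals from $\mathcal J$ under the substitution $s'=s$ form a visible set.
\end{lemma}
\begin{proof}
By~\eqref{product}, dividing one of the ideals by a monomial only shifts the Hilbert function. So we may assume that $(s,s')\in\mathcal J$. Denote the substitution by a bar. Choose $J_1,\ldots,J_n\in\mathcal J$ and put $I=\bigcap J_j(z_j)$. By~\eqref{product} we have $\overline I=\bigcap\overline J_j(z_j)$.

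Append $k$ copies of the ideal $(s,s')$ and put $q(t)=(t-z_{n+1})\cdots(t-z_{n+k})$. The new intersection is
\[I^{(k)}=I\cap(s-s',q(s)).\]
Its image under the substitution is $q(s)\overline I$ by~\eqref{product}, and the kernel is $I\cap(s-s')$. We claim that, given $D$, for all sufficiently large $k$ and all $z$ one has
\begin{equation}\label{mergeeq}
\dim I^{(k)}_{\le k+D}=\dim\big(I\cap(s-s')\big)_{\le k+D}+\dim\overline I_{\le D}.
\end{equation}
This will prove the lemma. Indeed, the left-hand side is visible, and the first term on the right equals the visible function $\dim I^{(k+D+1)}_{\le k+D}$.

For~\eqref{mergeeq} we must show that, for every $F\in\overline I_{\le D}$, the polynomial $q(s)F$ has a preimage in $I_{\le k+D}$. Such a preimage automatically lies in $I^{(k)}$. Let $a$ bound the exponent of $s'$ in the generators of all $J_j$. Each generator divides $(s')^a$ times its own image. Hence $p(s')^aF\in I$, where $F$ is viewed as a polynomial not involving $s'$.

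Divide with remainder: $q=p^aq'+q''$ with $\deg q''<an$. Then $p(s')^aq'(s')F$ lies in $I_{\le k+D}$, and it remains to lift $q''(s)F\in\overline I_{\le an+D}$. By~\eqref{product} the ideal $I$ has a set of generators whose number and degrees do not depend on $z$. Their images generate $\overline I$. By Hermann's theorem~\cite{H}, an element of a polynomial ideal is a combination of given generators with coefficients whose degrees are bounded in terms of the number of variables, the number and degrees of the generators and the degree of the element. So $q''(s)F$ has a preimage in $I$ of degree bounded independently of $z$ and $k$. It suffices to take $k$ greater than this bound.
\end{proof}

\begin{lemma}\label{allideals}
For arbitrary nonzero monomial ideals $J_1,\ldots,J_n\subset\bC[V]$ and every $D$, the function $z\mapsto\dim\big(\bigcap_jJ_j(z_j)\big)_{\le D}$ is visible.
\end{lemma}
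\begin{proof}
Let $J_j$ be given by $b_j$ monomial generators. Adjoining a variable which occurs in no generator replaces the Hilbert function with its partial sums, so we may assume that there are no such variables. We construct a set of intervals in a long diagram of type $\mathrm A$.

Choose disjoint long segments $\Sigma_1,\ldots,\Sigma_n$ of nodes and a node $k_j$ in the middle of each $\Sigma_j$. To every occurrence of a variable in a generator of $J_j$, counted with multiplicity, assign an interval lying in $\Sigma_j$ and containing $k_j$. Call these intervals \emph{short}. We require all their endpoints to be distinct, and two short intervals in $\Sigma_j$ to be nested exactly when they come from the same generator. To achieve this, list the left endpoints generator by generator. List the right endpoints with the same order of generators but the opposite order inside each generator.

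Next, order the occurrences of each variable in all the ideals linearly. For any two consecutive occurrences, with short intervals $[a,b]$ and $[a',b']$, choose new nodes $L$ to the left and $R$ to the right of all segments. Add the three \emph{long} intervals
\[[a,R],\qquad[L,R],\qquad[L,b'].\]
Call two of the chosen intervals \emph{linked} if they have the same left endpoint or the same right endpoint. No endpoint is shared by three intervals. The graph of links is a disjoint union of paths, one for each variable in $V$.

Let $\widetilde V$ be the set of all chosen intervals, viewed as variables, let $m=|\widetilde V|$ and let $\bfm$ be the indicator vector of $\widetilde V$. Then $\Lambda=\bC[\widetilde V]$, and by Theorem~\ref{transfer} the set of all ideals $J_{\Delta_\la}$ is visible. We use two kinds of weights.

First, let $\la=(b_j-1)\om_{k_j}+m\sum_{k\notin\Sigma_j}\om_k$. It imposes no condition on the intervals not contained in $\Sigma_j$. A set of short intervals in $\Sigma_j$ is a union of $b_j-1$ sets of pairwise nested intervals if and only if it omits all intervals of some generator. Thus $J_{\Delta_\la}$ is obtained from $J_j$ by replacing each occurrence of a variable with its own short interval.

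Second, let $s,s'$ be linked with common left endpoint $a$, and let $\la=\om_a+m\om_{a-1}$ (with $\om_0=0$). There is no condition on the intervals containing $a-1$. At most one of $s,s'$ may be present in a member of $\Delta_\la$, and all the remaining intervals are excluded. Thus $J_{\Delta_\la}=g\cdot(s,s')$, where $g$ is the product of the excluded intervals. For a common right endpoint $b$ use $\om_b+m\om_{b+1}$.

Now apply Lemma~\ref{merge} to the links one after another. Each path is contracted to a single variable, and the ideals of the first kind become $J_1,\ldots,J_n$.
\end{proof}

\begin{lemma}\label{dependencies}
For arbitrary complexes $\Delta_1,\ldots,\Delta_n$ on $V$, the dimension of the space of affine dependencies between the points $z_c$, $c\in X$, is a visible function.
\end{lemma}
\begin{proof}
By Lemma~\ref{lagrange} with $l=1$ it is enough to show that all the functions $\dim I^\circ_{\le D}$ are visible. For $S\subset V$ let $I_S^\circ\subset\bC[S]$ be the space $I^\circ$ of the complexes restricted to $S$.

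The polynomials $p(s)/(s-z_j)$ and $p(s)s^k$ form a basis of $\bC[s]$, and each ideal $(s-z_j)$ is spanned by a part of it. Hence $I$ is spanned by a part of the product basis of $\bC[V]$, and
\[I=\bigoplus_{S\subset V}\ \bigoplus_{k\in\bZ_{\ge0}^{V\setminus S}}I^\circ_S\cdot\prod_{s\notin S}p(s)s^{k_s}.\]
The top degree forms of elements of different summands involve disjoint sets of monomials. Therefore
\[\dim I_{\le D}=\sum_{S,k}\dim(I_S^\circ)_{\le D-n|V\setminus S|-\sum k_s}.\]
The left-hand side is visible by Lemma~\ref{allideals}. The claim follows by induction on $|V|$.
\end{proof}

It remains to express the vanishing of a polynomial as an affine dependency. The first step, passing from a polynomial to a linear system, is a simple case of Valiant's construction~\cite{V}.

\begin{proof}[Proof of Theorem~\ref{universal}]
In view of Proposition~\ref{easy} we need to show that $[P=0]$ is visible. We may assume that $P$ has degree $e\ge1$ and involves only $z_1,\ldots,z_n$ with $n\ge2$. Allowing repeated summands, write
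\[P=\sum_a\prod_{k=1}^e(z_{i(a,k)}-z_{j(a,k)}).\]
Consider the following linear system in the unknowns $\mu_0$ and $\mu_{a,k}$, $1\le k\le e$, where $\mu_{a,0}$ stands for $\mu_0$:
\[(z_1-z_2)\mu_{a,k}=(z_{i(a,k)}-z_{j(a,k)})\mu_{a,k-1},\qquad (z_1-z_2)\sum_a\mu_{a,e}=0.\]
Its space of solutions has dimension $[P(z)=0]$. Index the unknowns by a set $B$. Every equation has the form $\sum_{b\in B}(z_{i_b}-z_{j_b})\mu_b=0$, with $i_b=j_b$ for the absent unknowns.

Put $\Omega=B\times\bZ/4$ and consider two partitions of $\Omega$ into pairs. The first joins $(b,0)$ with $(b,1)$ and $(b,2)$ with $(b,3)$. The second joins $(b,1)$ with $(b,2)$ and $(b,3)$ with $(b,0)$. Let $V$ consist of the following maps $\kappa:\Omega\to\{1,\ldots,n\}$:
\begin{enumerate}[label=(\roman*)]
\item all maps constant on the pairs of the first partition, and all maps constant on the pairs of the second;
\item for each equation, the map with $\kappa(b,0)=i_b$ and $\kappa(b,\varepsilon)=j_b$ for $\varepsilon\ne0$.
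\end{enumerate}
For $o\in\Omega$ define $c_o:V\to\{1,\ldots,n\}$ by $c_o(\kappa)=\kappa(o)$. These maps are distinct. Let $\Delta_j$ consist of all subsets of the sets $c_o^{-1}(j)$, $o\in\Omega$.

We claim that the $c_o$ are the only admissible maps. Let $c$ be admissible, with $c^{-1}(j)\subset c_{o_j}^{-1}(j)$ for each $j$. This means that $\kappa(o_j)=j$ whenever $j=c(\kappa)$. If all $o_j$ equal $o$, then $c=c_o$. Otherwise, for one of the two partitions no pair contains all the $o_j$. Assign to each pair of this partition a number $j$ such that $o_j$ is not in that pair. We obtain a map $\kappa\in V$ with $\kappa(o_j)\ne j$ for all $j$, a contradiction.

An affine dependency is therefore a function $\mu$ on $\Omega$ with $\sum\mu(o)=0$ and $\sum\mu(o)z_{\kappa(o)}=0$ for all $\kappa\in V$. Together with the first condition, the maps (i) say that the sum of $\mu$ over every pair is zero, i.e.\ that $\mu(b,\varepsilon)=(-1)^\varepsilon\mu_b$. The maps (ii) then give exactly our linear system. By Lemma~\ref{dependencies} the function $[P=0]$ is visible.
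\end{proof}

For $z\in\mZ$ and $j\ge3$ put $\tau_j(z)=(z_j-z_1)/(z_2-z_1)$.

\begin{cor}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Let $Y\subset\mZ$ have a constructible indicator function. Then there are $N$ and a single tuple $\ula$ of $\fsl_N$-weights such that the graded character of the fusion product at $z$ determines whether $z\in Y$.
\item Two sequences $z,z'\in\mZ$ give the same graded characters for all $N$ and $\ula$ if and only if the numbers $\tau_j(z)$ and the numbers $\tau_j(z')$ satisfy the same polynomial relations over $\bQ$.
\item A sequence $z$ gives the generic graded character for all $N$ and $\ula$ if and only if the $\tau_j(z)$ are algebraically independent over $\bQ$.
\end{enumerate}
\end{cor}
\begin{proof}
The indicator function of $Y$ is expressed through finitely many tuples of weights. Pad them with zeros to a common length, place them on disjoint subdiagrams of a longer diagram and add them up. Then (a) follows from Remark~\ref{levi}. By the theorem, $z$ and $z'$ give the same characters exactly when all functions $[P=0]$ agree on them, which is (b). The proof of Proposition~\ref{easy} shows that algebraically independent $\tau_j$ give the generic characters, so (c) follows from (b).
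\end{proof}

\section{Counterexamples in rank two}\label{counterex}

The above construction needs a long Dynkin diagram. In this section we use only two nodes and prove the following.

\begin{theorem}\label{ranktwo}
Let $\fg$ be a simple Lie algebra. The graded characters of all fusion products of irreducible $\fg$-modules are independent of the points if and only if $\fg=\fsl_2$.
\end{theorem}

Let $r=2$ and denote the intervals by $x=[1,1]$, $y=[2,2]$ and $w=[1,2]$. Writing $(a,b)$ for $a\om_1+b\om_2$, we have
\[\Pi_{(a,b)}=\{T\mid T_x\le a,\ T_y\le b,\ T_x+T_y+T_w\le a+b\}.\]
We set
\[\bfm_x=\bfm_y=2,\qquad\bfm_w=11,\qquad n=60.\]

It is convenient to view $\Lambda$ as a component of an algebra. Let
\[\mS=\Sym_\bC(\bC[s]x\oplus\bC[s]y\oplus\bC[s]w),\]
and write $\an\phi$ for the generator corresponding to an element $\phi$ of the direct sum. For a letter $\ell\in\{x,y,w\}$ put $\deg\an{s^k\ell}=k$. Let $\mS_\bfm$ be spanned by the products $\an{g_1\ell_1}\cdots\an{g_{15}\ell_{15}}$ in which each letter $\ell$ occurs $\bfm_\ell$ times. Send such a product to the symmetrization of $\prod g_i(s_i)$, where the $s_i$ are distinct variables of types $\ell_i$. This identifies $\mS_\bfm$ with $\Lambda$ and preserves degrees.

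Introduce variables $t$ and $c=(c_x,c_y,c_w)$, with $\deg t=1$ and $\deg c_\ell=0$. Define a homomorphism
\[\theta_t:\mS\to\mS[t,c],\qquad\an{g\ell}\mapsto\an{g\ell}+c_\ell\,g(t).\]
For $F\in\mS_\bfm$ and $\zeta\in\bC$, the coefficient of $c^T$ in $\theta_\zeta F$ is a nonzero multiple of the result of setting $T_\ell$ variables of each type $\ell$ equal to $\zeta$. The conditions defining $I\cap\Lambda$ are therefore bounds on the degrees of $\theta_{z_j}F$ in the variables $c$.

Split the sixty points into the sets of roots of seven monic polynomials $p_1,\ldots,p_7$ and assign weights to them as follows.
\[
\begin{array}{c|c|c|l}
\text{polynomial}&\text{degree}&\text{weight}&\text{condition on $\theta_\zeta F$ at each root $\zeta$}\\\hline
p_1&2&(1,14)&\text{degree at most 1 in }c_x\\
p_2&2&(14,1)&\text{degree at most 1 in }c_y\\
p_3&2&(0,8)&\text{degree at most 8 in }c_y,c_w\\
p_4&2&(8,0)&\text{degree at most 8 in }c_x,c_w\\
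p_5&2&(2,2)&\text{degree at most 4 in }c_x,c_y,c_w\\
p_6&11&(4,5)&\text{degree at most 9 in }c_x,c_y,c_w\\
p_7&39&(5,5)&\text{degree at most 10 in }c_x,c_y,c_w
\end{array}
\]

\begin{definition}
Let $A(z)$ be the space of those $F\in\mS_\bfm$ of degree at most 38 which satisfy the conditions in the table.
\end{definition}

The only further conditions defining $I\cap\Lambda$ come from the zero coordinates of $(0,8)$ and $(8,0)$. They say that the polynomial is divisible by $p_3$ in both variables of type $x$ and by $p_4$ in both variables of type $y$. This factor has degree 8 and does not vanish identically on any of the subspaces corresponding to the conditions in the table. Dividing by it, we obtain
\begin{equation}\label{Adim}
\dim A(z)=\dim(I\cap\Lambda)_{\le46}.
\end{equation}

For $F\in\mS_\bfm$ let $\rho(F)\in\mS[t]$ be the part of $\theta_tF$ of degree 10 in $c$, evaluated at $c=(1,1,1)$. The evaluation loses no information: a term containing the letter $\ell$ exactly $i$ times came with $c_\ell^{\bfm_\ell-i}$. Let $\sigma:\mS[t]\to\bC[t,s,x,y,w]$ be the $\bC[t]$-algebra homomorphism $\an\phi\mapsto\phi$. We will show that $\sigma\rho$ vanishes on $A(z)$ for generic $z$ but not for all $z$.

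Extend $\an\cdot$ by $\bC[t]$-linearity and put
\[u=s-t,\qquad\xi=u(x-w),\qquad\eta=u(y-w),\qquad\hat\ell=u^2\ell.\]
Thus $\hat x-\hat w=u\xi$ and $\hat y-\hat w=u\eta$. We abbreviate $q=p_5$.

\begin{lemma}\label{generic}
If $p_1,p_2,p_3$ are linearly independent, then $\sigma\rho$ vanishes on $A(z)$.
\end{lemma}
\begin{proof}
Let $F\in A(z)$. The part of $\theta_tF$ of degree greater than 10 in $c$ has degree at most 38 in $t$ and vanishes at the 39 roots of $p_7$. Hence it is zero, and the part $\Theta$ of degree 10 is the top one.

The elements $\an{u^k\ell}$ freely generate $\mS[t]$ over $\bC[t]$. In these generators $\theta_t$, extended $\bC[t]$-linearly, just adds $c_\ell$ to $\an\ell$. Therefore $\Theta$ does not involve $\an x,\an y,\an w$. Further, differentiating with the $\an{s^k\ell}$ fixed gives
\[\frac{\partial}{\partial t}\theta_tF=\sum_\ell c_\ell\frac{\partial}{\partial\an{u\ell}}\theta_tF.\]
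Comparing the parts of degree 11 in $c$, we see that the operator on the right annihilates $\Theta$. Hence $\rho(F)$ is a form of degree 5 over $\bC[t]$ in $\an\xi$, $\an\eta$ and the $\an{u^k\ell}$ with $k\ge2$. Consequently, the polynomial $\sigma\rho(F)$ has the following property.
\begin{enumerate}[label=(\roman*)]
\item The coefficient of $(x-w)^i(y-w)^jw^{5-i-j}$ is divisible by $u^{10-i-j}$.
\end{enumerate}

Next, $\theta_tF$ is obtained from $\theta_\zeta F$ by adding $c_\ell(g(t)-g(\zeta))$ to each $\an{g\ell}$. So if $\theta_\zeta F$ has degree at most $b$ in a group of the variables $c$, then the part of $\theta_tF$ of degree $b+i$ in this group is divisible by $(t-\zeta)^i$. A term of $\Theta$ containing the letter $x$ exactly $i$ times has degree $2-i$ in $c_x$ and degree $8+i$ in $c_y,c_w$, and similarly for $y$. The first four rows of the table therefore give two more properties of $\sigma\rho(F)$.
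\begin{enumerate}[label=(\roman*),start=2]
\item The coefficient of $x^iy^jw^{5-i-j}$ is divisible by $p_3(t)^ip_4(t)^j$. Hence so is the coefficient of $(x-w)^i(y-w)^jw^{5-i-j}$.
\item The specialization at $x=0$ is divisible by $p_1(t)$, and the one at $y=0$ by $p_2(t)$.
\end{enumerate}
The same argument shows that $\sigma\rho(F)$ is divisible by $q(t)^6p_6(t)$. It is also divisible by $q(s)$. Indeed, $\sigma\theta_tF$ is symmetric under exchanging $(t,c_x,c_y,c_w)$ with $(s,x,y,w)$, so its part of degree 5 in $x,y,w$ vanishes when $s$ is a root of $q$.

Thus $\sigma\rho(F)=p_6(t)q(t)^6q(s)H$, where $H$ has degree at most $38-25=13$ in $t,u$. The removed factor is coprime to $u$ and to $p_1(t),\ldots,p_4(t)$, so $H$ satisfies (i)--(iii). By (i) and (ii) the coefficient of $u^{10-e}$ in $H$ has the form
\[\sum_{i+j\ge e}h_{ij}(t)\,p_3(t)^ip_4(t)^j\,(x-w)^i(y-w)^jw^{5-i-j},\qquad\deg h_{ij}\le3+e-2(i+j).\]
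By (iii),
\[p_1\ \Big|\ \sum_i(-p_3)^ih_{ij}\quad\text{for all }j,\qquad p_2\ \Big|\ \sum_j(-p_4)^jh_{ij}\quad\text{for all }i.\]
We check that all $h_{ij}$ vanish.

If $e\ge2$, then only terms with $i+j=e$ can occur, and $\deg h_{ij}\le1$. Each $h_{ij}$ is divisible by $p_1$, hence is zero.

If $e\le0$, then only terms with $i+j\le1$ can occur. The polynomials $h_{01}$ and $h_{10}$ have degree at most 1 and are divisible by $p_1$ and $p_2$ respectively, so they vanish. Then $h_{00}$ has degree at most 3 and is divisible by $p_1p_2$, so it vanishes too.

If $e=1$, then $1\le i+j\le2$. The polynomials $h_{20},h_{11},h_{02}$ are constants, and $h_{10},h_{01}$ have degree at most 2. From $p_1\mid h_{02}$ and $p_2\mid h_{20}$ we get $h_{02}=h_{20}=0$. The remaining conditions read
\[h_{10}\in\bC p_1,\qquad h_{01}\in\bC p_2,\qquad h_{01}-h_{11}p_3\in\bC p_1,\qquad h_{10}-h_{11}p_4\in\bC p_2.\]
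By linear independence the second and third give $h_{01}=h_{11}=0$. Then the first and fourth give $h_{10}=0$.
\end{proof}

To construct elements of $A(z)$ we use the determinants
\[[\phi_1,\ldots,\phi_k]=\det\big(\an{s^{i-1}\phi_j}\big)_{i,j=1}^k=\det\big(\an{u^{i-1}\phi_j}\big)_{i,j=1}^k,\qquad\phi_j=g_j(s)\ell_j,\]
which we call \emph{brackets}. In the second expression $\theta_t$ changes only the first row. Hence the image of a bracket has degree at most one in $c$, and its linear part is obtained by replacing the first row with $(c_{\ell_j}g_j(t))_j$. We call this linear part, evaluated at $c=(1,1,1)$, the \emph{symbol} of the bracket. If $F\in\mS_\bfm$ is a product of ten brackets, then $\rho(F)$ is the product of their symbols.

\begin{lemma}\label{special}
If $p_i(t)=t^2-i^2$ for $1\le i\le5$, then $\sigma\rho$ does not vanish on $A(z)$.
\end{lemma}
\begin{proof}
Inside $\an\cdot$ and inside brackets $q$ will mean $q(s)$. Put $\delta=s+t$, so that $u\delta=q(s)-q(t)=s^2-t^2$. Write $\{\phi,\psi\}=\an\phi\an{u\psi}-\an{u\phi}\an\psi$ and define
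\begin{gather*}
E_1=\an{q\hat x}\an\eta+\{\delta\hat x,\eta\},\qquad E_2=-\an{q\xi}\an{\hat y},\\
E_3=-\an{q\hat w}\an\eta-\{\delta\hat w,\eta\},\qquad E_4=\an{q\xi}\an{\hat w},\qquad E_0=\{\xi,\eta\}.
\end{gather*}
From $\hat x-\hat w=u\xi$ and $\hat y-\hat w=u\eta$ we get
\[E_1+E_2+E_3+E_4=-\{q(s)\xi,\eta\}+\{u\delta\xi,\eta\}=-q(t)E_0.\]
Put $P=p_1p_2p_3p_4\in\bC[t]$ and $P_i=P/p_i$. The last identity gives two expressions for one element of $\mS[t]$:
\begin{equation}\label{twoways}
E=\sum_{i=1}^4P_iE_i+PE_0=\sum_{i=1}^4(P_i-t^6)E_i+(P-t^6q(t))E_0.
\end{equation}
All the polynomials $P_i$, $P$, $q$ are even and monic. Therefore
\begin{equation}\label{drop}
\deg(P_i-t^6)\le4,\qquad\deg(P-t^6q(t))\le6.
\end{equation}

Call a product of ten brackets lying in $\mS_\bfm$ \emph{good} if it satisfies the conditions for $p_1,\ldots,p_5$ by a direct count. Precisely, if the condition for $p_i$ bounds by $b$ the degree in a group of variables $c_\ell$, then at most $b$ of the brackets may have an entry $g\ell$ with $\ell$ in this group and $p_i\nmid g$. A \emph{lift} of $E'\in\mS[t]$ is a linear combination $F$ of good products with
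\[\rho(F)=q(t)^6\an{\hat w}^3E'.\]
We say that the lift has degree at most $D$ if all these products do.

A good product has fifteen entries, so it contains a bracket with a single entry. Multiplying this entry by $g(s)$ keeps the product good and multiplies $\rho$ by $g(t)$. So if $E'$ has a lift of degree at most $D$, then $g(t)E'$ has a lift of degree at most $D+\deg g$.

In each row of the following table, take the expression in the middle column. Multiply each of its terms by $[w,sw]^3$ and by as many brackets $[qx]$, $[qy]$, $[qw]$ as are needed to land in $\mS_\bfm$. The factor $t^2$ in the second row is absorbed into a single-entry bracket as just explained.
\[
\begin{array}{c|c|c}
E'&\text{brackets}&\text{price}\\\hline
\an{q\hat x}\an\eta&[qx,qsx]\,[w,y]&P_1\\
\{\delta\hat x,\eta\}&[w,s^2x,y]-t^2[w,x,y]&P=p_1P_1\\
\{\delta\hat x,\eta\}&[x,s^2x,y]-[x,s^2x,w]&p_3P_1\\
\an{q\xi}\an{\hat y}&[qw,qx]\,[y,sy]&P_2\\
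\an{q\hat w}\an\eta&[qw,qsw]\,[w,y]&P_3\\
\{\delta\hat w,\eta\}&[w,s^2w,y]&P_3\\
\an{q\xi}\an{\hat w}&[qw,qx]\,[w,sw]&P_4\\
\{\xi,\eta\}&[w,x,y]&P
\end{array}
\]
Each resulting term is a product of ten brackets, and in six of them all entries are divisible by $q$. So the condition for $p_5$ holds. The degree is at most 23 in the first seven rows and at most 21 in the last.

The map $\rho$ takes the result to $q(t)^6\an{\hat w}^3E'$. To see this, use column operations to make the first row of each symbol $(1,0)$ or $(1,0,0)$. For instance, $[w,y]$ has symbol $\an\eta$, the bracket $[\ell,s\ell]$ has symbol $\an{\hat\ell}$, and $[qw,qx]$ has symbol $q(t)\an{q\xi}$. The expressions in the second and third rows equal $[w,u\delta x,y-w]$ and $[x,u\delta x,y-w]$, and both have symbol $\{\delta\hat x,\eta\}$.

The terms are made good by multiplying some single-entry brackets by $p_1(s),\ldots,p_4(s)$. For the condition for $p_1$ nothing is needed if both letters $x$ lie in one bracket. Otherwise one of them forms a bracket by itself, and we multiply it by $p_1$. For the condition for $p_3$, let $k$ brackets contain only the letter $x$. Then $10-k$ brackets contain $y$ or $w$, and we multiply $2-k$ single-entry brackets with the letter $w$ by $p_3$. There are always at least two such brackets. The conditions for $p_2$ and $p_4$ are treated symmetrically. In every term the product of the polynomials used divides the price listed in the table. Thus $E'$ times its price has a lift, of degree at most 23 (in the last row, 21) plus the degree of the price.

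Since $p_1-p_3$ is a nonzero constant, the second and third rows together give a lift of $P_1\{\delta\hat x,\eta\}$ of degree at most 31. By the first expression in~\eqref{twoways}, $E$ has a lift of degree at most 31. On the other hand, all prices outside the third row divide $P$. So $PE_i$ has a lift of degree at most 31 for $1\le i\le4$, and $PE_0$ has one of degree at most 29. By the second expression in~\eqref{twoways} and by~\eqref{drop}, $PE$ has a lift of degree at most 35.

Write $p_6=g'P+g''$ with $\deg g'=3$ and $\deg g''\le7$. Then $p_6(t)E=g'PE+g''E$ has a lift $F$ of degree at most 38. It satisfies the conditions for $p_1,\ldots,p_5$ because it is a combination of good products. It satisfies the condition for $p_7$ because each product has ten brackets, and then the condition for $p_6$ because $p_6(t)$ divides $\rho(F)$. Hence $F\in A(z)$.

Finally, $\sigma\{\phi,\psi\}=0$ for all $\phi,\psi$. Setting $w=0$ in $\sigma(E)$ therefore gives $q(s)(P_1-P_2)u^3xy\ne0$. Thus $\sigma\rho(F)=p_6(t)q(t)^6\hat w^3\sigma(E)\ne0$.
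\end{proof}

\begin{proof}[Proof of Theorem~\ref{ranktwo}]
For $\fsl_2$ the fusion product of irreducible modules is independent of the points by~\cite[Section 2.1]{FL}. Any other simple Lie algebra has two adjacent nodes in its Dynkin diagram. By Remark~\ref{levi}, Theorem~\ref{transfer} and~\eqref{Adim}, the function $\dim A(z)$ is then visible for $\fg$. It remains to see that it is not constant.

The space $A(z)$ is the kernel of a matrix depending polynomially on $z_1,\ldots,z_{60}$. If its dimension were constant, it would vary continuously in a Grassmannian, and the condition $A(z)\subset\ker\sigma\rho$ would be closed. But this condition holds on a dense set by Lemma~\ref{generic} and fails at the configurations of Lemma~\ref{special}.
\end{proof}

\begin{remark}
The fusion product of two graded cyclic modules does not depend on the two points, because any two pairs of points are related by an affine transformation. Hence the iterated product $(\ldots(L_{\la_1}*L_{\la_2})*\ldots)*L_{\la_n}$ involves no parameters. By Theorem~\ref{ranktwo}, for every $\fg\ne\fsl_2$ there are $\ula$ and $z$ for which its graded character differs from that of the $n$-fold fusion product. So the associativity part of~\cite[Conjecture 1.8]{FL} also fails for all such $\fg$.
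\end{remark}

\begin{remark}
Our constructions use many factors, and we do not know the least number of factors for which the graded character can depend on the points. Also, the rank in Theorem~\ref{universal} grows with the complexity of the function. In this section the lack of roots was compensated by taking a few roots with high multiplicities. It is natural to ask how far this can be pushed: is every constructible function visible already for $\fsl_3$?
\end{remark}

\end{document}
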